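# An upper bound on the critical temperature of the dilute Bose gas, linear in the scattering length

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the three-dimensional Bose gas with a repulsive finite-range interaction, hard spheres included, we prove $T_c\le T_c^0(1+Ca\rho^{1/3})$ in the thermodynamic limit, with a universal constant $C$. This is the order predicted by Lee and Yang and by the reduction to $\Phi^4_3$ theory. Earlier bounds were of order $\sqrt{a\rho^{1/3}}$. We also describe the normal phase up to the critical window, including the logarithmic $\Phi^4_3$ mass renormalization with its exact coefficient.

## 1. Introduction and results

Let $V:\mathbb R^3\to[0,\infty]$ be radial and measurable, vanish for $|x|>R$, and have scattering length $a\in(0,R]$. Hard spheres have $R=a$. We consider bosons with Hamiltonian
$$\sum_i-\Delta_i+\sum_{i<j}V(x_i-x_j)$$
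in a bounded open set $\Lambda$, with Dirichlet boundary conditions. An unbounded $V$ is understood as the monotone limit of $\min(V,n)$. We write $\gamma_\Lambda$ for the grand canonical one-particle density matrix, and $\Lambda_L=(-L/2,L/2)^3$. The ideal gas of density $\rho$ condenses at $T_c^0(\rho)=4\pi(\rho/\zeta(3/2))^{2/3}$.

### Previous results

Lee and Yang [8] predicted that the interaction shifts the critical temperature by a relative amount linear in $a\rho^{1/3}$. Baym, Blaizot, Holzmann, Laloë and Vautherin [3] explained this by reducing the critical gas to the complex $\Phi^4_3$ field. Simulations of that field give the coefficient $1.3$ [1, 7]. Other arguments, such as Huang's [6], predicted a shift of order $\sqrt{a\rho^{1/3}}$. The linear law is a theorem within the Bogoliubov variational approximation [13].

For the many-body Hamiltonian itself, the best results have the form
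$$T_c/T_c^0\le 1+(C+o(1))\sqrt{a\rho^{1/3}}.$$
Seiringer and Ueltschi [16] proved this with $C\approx5.09$. Nam, Nguyen, Stuhl and Suhov [11] recently obtained $C\approx3.52$. Both proofs need a negative chemical potential $\mu$, whereas the transition is expected at $\mu\approx16\pi a\rho>0$.

On the field theory side, Nam, Zhu and Zhu [12] derived the $\Phi^4_3$ measure from quantum Gibbs states, and Liang [9] strengthened their result. These works treat a box of the size of the correlation length, and a potential whose range far exceeds the interparticle distance. They give no bound on $T_c$.

### New results

**Theorem 1.** There are universal constants $c_0,C_0>0$ such that the following holds whenever $R\rho^{1/3}\le c_0$ and
$$T\ge T_c^0(\rho)\,\big(1+C_0\,a\rho^{1/3}\big).$$

1. For any grand canonical Gibbs states in $\Lambda_L$ at temperature $T$ whose densities tend to $\rho$, there are $A,B>0$ with $\gamma_{\Lambda_L}(x,y)\le Ae^{-B|x-y|}$ for all large $L$.
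2. In the canonical Gibbs state with $N/L^3\to\rho$, the largest eigenvalue of the one-particle density matrix is $o(N)$.

Thus $T_c\le T_c^0(1+C_0a\rho^{1/3})$. In particular, the square-root law of [6] is false.

For the next theorem we scale lengths so that $T=1$. Let
$$p_t(x)=(4\pi t)^{-3/2}e^{-|x|^2/4t},\qquad g(x)=\sum_{n\ge1}e^{-m^2n}p_n(x).$$
Then $g$ is the density matrix of the ideal gas with correlation length $1/m$.

**Theorem 2.** There is a universal constant $M$ with the following property. If $T=1$, $R\le1$ and $Ma\le m\le1$, there is a chemical potential
$$\mu(m)=-m^2+16\pi a\,g(0)-8a^2\log(1/m)+O(aR)\tag{1.1}$$
for which the statements below hold. All constants are universal.

(a) For every $\Lambda$ and every $\mu\le\mu(m)$, the partition function is finite and
$$\gamma_\Lambda(x,y)\le g(x-y)+Ca\,e^{-m|x-y|/2}.$$

(b) At $\mu=\mu(m)$,
$$\limsup_{L\to\infty}|\gamma_{\Lambda_L}(x,y)-g(x-y)|\le Ca\,e^{-m|x-y|/2},$$
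and every limit point of the density is $g(0)+O(a)$.

(c) At $\mu=\mu(m)$, let $u_L(x_1,x_2;y_1,y_2)$ be the two-particle density matrix in $\Lambda_L$, of trace $\langle N(N-1)\rangle$, minus its two Wick pairings. Every limit point of $\int u_L(0,x_2;y_1,y_2)\,dx_2\,dy_1\,dy_2$ equals
$$-16\pi a\,\big(2\sinh(m^2/2)\big)^{-4}\,\big(1+O(a/m)\big).$$

Taking $m=Ma$ gives exponential decay for
$$\mu\le16\pi a\rho_0-8a^2\log(1/a)-CaR,\qquad \rho_0=\zeta(3/2)(4\pi)^{-3/2}.$$
The first two terms are exactly those predicted for the critical chemical potential by Arnold and Tomášik [2]. The logarithm is the analogue of the counterterm $6b^\varepsilon$ of [12]. By (c), the dimensionless coupling is of order $a/m$. At $m=Ma$ it does not vanish as $a\to0$, so the theorem reaches the regime of non-Gaussian fluctuations.

We do not compute $C_0$, identify a scaling limit, or prove a lower bound on $T_c$. Condensation of dilute hard spheres at some positive temperature is the subject of the preprint [14].

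### Method

We follow the strategy of Brydges, Fröhlich and Sokal [4] for $\Phi^4_3$: expand the Dyson equation to second order in the full propagator, then use a continuity argument. Their proof rests on the Griffiths inequality, by which a repulsive external potential lowers the propagator. No such inequality is known for the Bose gas. An external potential also thins out the surrounding gas, which weakens the repulsion that compensates for $\mu>0$.

We therefore run the continuity argument for all repulsive external potentials at once. We measure the error against the part of the free propagator that the potential removes. The key estimate, Lemma 6(c), shows that the gain from thinning the gas is at most $Ca/m$ times this loss, plus a harmless term.

Until Section 8 we assume $T=1$, $R\le1$ and $Ma\le m\le1$. The letters $C,c$ and the symbols $\lesssim,\asymp,O(\cdot)$ refer to universal constants that do not depend on the large constant $M$.

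## 2. The loop gas in an environment

We identify operators with their kernels, and a function of one variable with the associated convolution operator. Let $p=p_1$, and let $P$ be convolution by $p$.

A *bead* is a continuous path $b:[0,1]\to\mathbb R^3$, with initial point $b_-$ and final point $b_+$. Let $W_{xy}$ be the Brownian bridge measure of mass $p(x-y)$, and put $db=dx\,dy\,W_{xy}(db)$. Define
$$f(b,b')=1-\exp\Big(-\int_0^1V(b(t)-b'(t))\,dt\Big).$$
Define $f_1$ and $f_2$ in the same way on $[0,\frac12]$ and $[\frac12,1]$, so that $1-f=(1-f_1)(1-f_2)$.

An *environment* is a product $w=w_1w_2$, where $w_1$ and $w_2$ are Borel functions of the first and second half of a bead, with values in $[0,1]$. Examples are the indicator $1_\Lambda$ that the bead stays in $\Lambda$, and $e_b=1-f(b,\cdot)$. For a family $\omega$ of beads put $e_\omega=\prod_{b\in\omega}e_b$. For $t\le1$, let $\mathcal W_t$ be the set of environments with $w\le t1_\Lambda$.

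A *leg* $l=(x\to y)$ is an ordered pair of points. A path along $l$ is a sequence of $n\ge0$ consecutive beads leading from $x$ to $y$. Paths are integrated with $\sum_{n\ge0}W^n_{xy}$, where $W^n_{xy}$ is the bridge measure of duration $n$ and $W^0_{xy}=\delta(x-y)$. Loops are integrated with $\sum_{n\ge1}n^{-1}\int dx\,W^n_{xx}$.

Fix $z\in(0,2]$. For a list $\mathbf l$ of legs and $w\in\mathcal W_1$, put
$$Z_w(\mathbf l)=\sum_{j\ge0}\frac1{j!}\int\prod_b z\,w(b)\prod_{\{b,b'\}}\big(1-f(b,b')\big).$$
The integral is over $j$ loops and one path along each leg. The products run over all their beads and pairs of beads. Write
$$Z_w=Z_w(\emptyset),\qquad \Gamma_w(\mathbf l)=Z_w(\mathbf l)/Z_w,\qquad \Gamma_w(x,y)=\Gamma_w(x\to y)=\delta(x-y)+\gamma_w(x,y).$$
Relations containing $\delta$'s are meant pointwise, for each choice of the set of empty paths.

We use the Feynman–Kac formula in Ginibre's form [5, 16]. For $w=t1_\Lambda$, it says that $Z_w$ is the partition function at fugacity $tz$ and that $\gamma_w=\gamma_\Lambda$. The $k$-particle density matrix is the $\delta$-free part of $\Gamma_w(\mathbf l)$, summed over the $k!$ pairings of its arguments.

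Two identities follow directly from the definition.

**Chain rule.** If $\Gamma_w(\mathbf l;d\omega)$ denotes the measure induced on the open paths, then
$$\Gamma_w(\mathbf l,\mathbf l')=\int\Gamma_w(\mathbf l;d\omega)\,\Gamma_{we_\omega}(\mathbf l').\tag{2.1}$$

**Marking.** For $l=(x\to y)$ let $l_b=(x\to b_-,\ b_+\to y)$. An argument $\mathbf l*b$ denotes a sum over the lists obtained from $\mathbf l$ by replacing one leg $l$ with $l_b$, or by adding the leg $b_+\to b_-$. Inserting $\sum_b\psi(b)$ into the integral $Z_w(\mathbf l)$ gives
$$z\int db\;w(b)\psi(b)\,Z_{we_b}(\mathbf l*b).\tag{2.2}$$
The term containing $l_b$ accounts for the beads on the path along $l$.

Finally we define the noninteracting objects. With $\kappa=e^{-m^2}$, put
$$P_w(x,y)=\int W_{xy}(db)\,w(b),\qquad G_w=\sum_{n\ge0}(\kappa P_w)^n=\delta+g_w,$$
$$G=\delta+g,\qquad D=D_w=G-G_w\ge0,\qquad S_0(x)=e^{-m|x|/2}(1+m|x|)^{-4}.$$

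**Proposition 3.** If $M$ is large enough and $z$ is given by (6.1) below, then for every $\Lambda$ and $w\in\mathcal W_1$ we have $Z_w<\infty$ and
$$|\gamma_w-g_w|\lesssim\frac am\,(D_w+mS_0).\tag{2.3}$$

Sections 3–6 prove this proposition.

## 3. Preliminary estimates

### 3.1 Convolutions

Let $\langle x\rangle=\min(1+|x|,1/m)$, and put
$$S_\alpha(x)=\langle x\rangle^{-\alpha}S_0(x),\qquad S=S_1,\qquad \tilde S_\alpha(x)=e^{m|x|/2}S_\alpha(x).$$
The integral $I_\alpha=\int\tilde S_\alpha$ is $O(m^{\alpha-3})$ for $\alpha<3$, $O(\log(2/m))$ for $\alpha=3$, and $O(1)$ for $\alpha>3$. Clearly
$$S_\alpha(x+v)\lesssim e^{|v|}S_\alpha(x),\qquad S_\alpha(x+v)\asymp S_\alpha(x)\ \text{ if }|v|\le\langle x\rangle/2.\tag{3.1}$$
The longer of two vectors $u,v$ has length at least $|u+v|/2$. Hence, for $0\le\theta\le\min(\alpha,\alpha')$,
$$S_\alpha(u)S_{\alpha'}(v)\lesssim S_\theta(u+v)\big(\tilde S_{\alpha+\alpha'-\theta}(u)+\tilde S_{\alpha+\alpha'-\theta}(v)\big),\tag{3.2}$$
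$$S_\alpha*S_{\alpha'}\lesssim I_{\alpha+\alpha'-\theta}\,S_\theta.\tag{3.3}$$
Two applications of (3.2) and Cauchy–Schwarz give
$$\int\prod_{i=1}^4S(x_i-v)\,dv\lesssim m^{-1}S(x_1-x_2)S(x_3-x_4).\tag{3.4}$$
For $|v|\ge\langle x\rangle/2$ we have $S_3(v)\lesssim\langle x\rangle^{-1/2}S_{5/2}(v)$, so
$$\int_{|v|\ge\langle x\rangle/2}S_3(v)\big(S(x-v)+S(x)\big)\,dv\lesssim m^{-1/2}S_{3/2}(x).\tag{3.5}$$

Summing heat kernels and using $m^2n+|x|^2/8n\ge m|x|/\sqrt2$ gives $|\nabla^jg|\lesssim S_{1+j}$ for $j\le2$. Also $g(x)\gtrsim\langle x\rangle^{-1}$ for $|x|\le1/m$. Consequently
$$m^2G*S_0\asymp S_0,\qquad S\asymp g+mS_0\asymp G*\phi,\qquad \phi:=p*(\delta+m^3S_0).\tag{3.6}$$
Fix $C_1$ with $g+mS_0\le C_1S$. Put $\mathcal G=\delta+C_1S$, and $\mathcal G(\mathbf l)=\prod_{l\in\mathbf l}\mathcal G(l)$.

### 3.2 Collisions

Let $X$ be Brownian motion with generator $2\Delta$, started at $r$. Its *killing time* $\tau$ is the first time at which $\int_0^tV(X_s)\,ds$ exceeds an independent exponential clock. If $\eta(r)=\mathbb P_r(\tau<\infty)$, then $1-\eta$ is the zero-energy scattering solution [10, Appendix C]. Thus
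$$\eta(r)=\int\frac{U(dv)}{8\pi|r-v|}\le\frac a{|r|},$$
where $U$ is a positive radial measure of mass $8\pi a$ on $\{|v|\le R\}$. For $|r|\ge2R$, the path must reach the sphere of radius $|r|/2$ before it is killed. Therefore
$$\mathbb P_r(\tau\le1)\lesssim a|r|^{-1}e^{-c|r|^2}.\tag{3.7}$$

Let $f_{xy}(b)=\int W_{xy}(db')f(b,b')$. For two beads with endpoints $(x_1,y_1)$ and $(x_2,y_2)$, put
$$\Theta_{12}=\big(|x_1-x_2|^{-1}+|y_1-y_2|^{-1}\big)\,e^{-c\operatorname{diam}\{x_1,x_2,y_1,y_2\}^2}.$$
Let $\nu(db)=\big(e^{|b_+-b_-|}+\delta(b_+-b_-)\big)db$, and let $F$ be the operator on $L^2(\nu)$ with kernel $f$. For $i\in\mathbb Z^3$, let $\chi_i$ be the indicator of $b_-\in i+[0,1)^3$.

**Lemma 4.**

(a) $\|f_{x_2y_2}\|_{L^2(W_{x_1y_1})}\lesssim a\Theta_{12}$. Consequently $\|\chi_if_{xy}\|_{L^2(\nu)}\lesssim ae^{-c|x-i|^2-c|y-i|^2}$.

(b) $\|\chi_iF\chi_j\|\lesssim ae^{-c|i-j|^2}$.

*Proof.* (a) By $f\le f_1+f_2$ and time reversal, it suffices to treat $f_1$. Let $\mathbf B=(B,B',B'')$ be independent Brownian motions started at $(x_1,x_2,x_2)$, and let $r=x_1-x_2$. Let $\tau',\tau''$ be the killing times of $B-B'$ and $B-B''$, with independent clocks. The squared norm is
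$$\mathbb E\big[1_{\tau',\tau''<1/2}\;p_{1/2}^{\otimes3}\big(\mathbf B_{1/2}-(y_1,y_2,y_2)\big)\big].$$
By symmetry it suffices to show, for some small $\alpha>0$, that
$$\mathbb E\big[1_{\tau'\le\tau''<1/2}\,e^{\alpha|\mathbf B_{1/2}-\mathbf B_0|^2}\big]\lesssim a^2|r|^{-2}e^{-c|r|^2}.\tag{3.8}$$

Suppose a pair starts at separation $r$ and is killed at time $\tau$. Its relative coordinate has then moved by at most $|r|+1$, and the six orthogonal coordinates are independent of $\tau$. So (3.7) gives
$$\mathbb E\big[1_{\tau\le1}\,e^{6\alpha|\mathbf B_\tau-\mathbf B_0|^2}\big]\lesssim a|r|^{-1}e^{-c|r|^2}.$$
Split the displacement in (3.8) at $\tau'$ and $\tau''$. The strong Markov property, the last estimate and Cauchy–Schwarz bound the left side of (3.8) by
$$Ca\,\big(a|r|^{-1}e^{-c|r|^2}\big)^{1/2}\;\mathbb E\big[1_{\tau'<\infty}|B_{\tau'}-B''_{\tau'}|^{-2}\big]^{1/2}.$$
Averaging over $B''$ replaces the inverse square by at most $C(|B_{\tau'}-x_2|^2+\tau')^{-1}$.

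Let $\sigma$ be the first time that $B$ or $B'$ has moved by $|r|/4$. The event $\tau'\le\sigma$ contributes at most $C|r|^{-2}\eta(r)$. The event $\sigma<\tau'<\infty$ contributes at most $C(a/|r|)\,\mathbb E\sigma^{-1}$. Both are $O(a|r|^{-3})$, which proves (3.8).

(b) Write $b=u+\xi$ with $\xi(0)=0$. Then $\nu=du\,\nu_0(d\xi)$, where $\nu_0$ is finite and $\|\xi\|_\infty$ has Gaussian tails. For fixed $\xi,\xi'$, the kernel $f$ is a convolution kernel in $u$. It has mass
$$s(\xi,\xi')=\int f(u+\xi,\xi')\,du$$
and range at most $\|\xi\|_\infty+\|\xi'\|_\infty+1$. By the Young and Hölder inequalities, it suffices to prove $\|s\|_{L^4(\nu_0\otimes\nu_0)}\lesssim a$.

First let $\xi,\xi'$ be free Brownian motions. Write $s^k$ in terms of the killing times of $k$ translates of $\xi-\xi'$, and order these times. Apply the strong Markov property, integrating out the translations from last to first. This is Kac's moment argument, and it gives
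$$\mathbb Es^k\le k!\Big(\int\mathbb P_r(\tau\le1)\,dr\Big)^k\le k!\,(Ca)^k.$$
Under $\nu_0$, the increments on either half of $[0,1]$ have a square-integrable density with respect to Wiener measure. The claim follows from $f\le f_1+f_2$ and the case $k=8$. ∎

Define the two-body kernel
$$K_w(x_1,x_2;y_1,y_2)=\iint W_{x_1y_1}(db)\,W_{x_2y_2}(db')\;w(b)w(b')f(b,b').$$
Let $K$ be the same kernel with $w\equiv1$, and let $Q=P-P_w$. Lemma 4(a) and Cauchy–Schwarz give
$$K\lesssim a\Theta_{12},\qquad 0\le K-K_w\lesssim a\Theta_{12}\Big(\sqrt{Q(x_1,y_1)}+\sqrt{Q(x_2,y_2)}\Big),\tag{3.9}$$
$$\int\prod_{i=1}^3W_{x_iy_i}(db_i)\,f(b_1,b_2)f(b_1,b_3)\lesssim(a^2\Theta_{12}\Theta_{13})^\theta,\qquad\theta\in\{\tfrac34,1\}.\tag{3.10}$$
The case $\theta=\frac34$ follows because the left side is also bounded.

### 3.3 Diagrams

A *diagram* is an integral over a bounded number of points, with other points held fixed, of a product of lines and vertex factors.

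- A line is $S$ or $\mathcal G$. A line $\mathcal G$ runs from a final point of a bead, or an external point, to an initial point of a bead, or an external point. Each point is an end of at most one line $\mathcal G$.
- The vertices are disjoint groups of beads. A vertex factor is $e^{-c\operatorname{diam}^2}$, taken over the endpoints in the group, times singular factors $|u-u'|^{-\theta}$. Here $u,u'$ are the initial points of two beads of the group, or their final points.

**Lemma 5.** Suppose that, whichever $\delta$'s are selected from the lines, each vertex has at most one fixed initial point and at most one fixed final point. Suppose also that one of the following holds:

- the exponents $\theta$ sum to less than $3$;
- all exponents equal $1$, and each vertex has at most one singular factor.

Then the diagram is at most $C$ times the integral obtained by shrinking each vertex to a point and replacing each line by $S$. A Gaussian factor in the distance between fixed points of one vertex may be kept.

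*Proof.* Confine each point to a unit cube, and select either $\delta$ or $S$ in each line. The function $S$ is constant on cubes up to a bounded factor. A $\delta$ forces two cubes to coincide, in which case $S\gtrsim1$.

A $\delta$ never identifies the two points of a singular factor, and every such factor contains an integration variable. The integral of the singular factors over the cubes is therefore bounded. In the first case this follows from Hölder's inequality. In the second, each variable occurs in at most two factors and $|u|^{-1}\in L^2_{\rm loc}$, so repeated use of Cauchy–Schwarz applies.

By (3.1), moving the ends of the lines to one point of their vertex costs $e^{C\operatorname{diam}}$. The Gaussian absorbs this factor. ∎

## 4. The killed free path

Fix $w\in\mathcal W_1$ and put $H=\kappa G_wQ$. The resolvent identity gives $D=HG$. Since $\kappa PG=G-\delta$ and $\kappa PG_w\ge G_w-\delta$, we also have $\kappa PD\le D$.

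The following two functions measure the killing near $x$. They act as multiplication operators.
$$q(x)=(HS)(x,x),\qquad k(x)=\iint e^{-c|x-s|^2-c|x-t|^2}\,Q(s,t)\,\big(1+\delta(s-t)\big)\,ds\,dt.$$
Here $c>0$ is any fixed small constant.

**Lemma 6.**

(a) $HS_0\lesssim S_0$ and $HS\lesssim D+mS_0$.

(b) $(P^nDP^{n'})(x,x)+(P^nQS)(x,x)\lesssim q(x)$ for $1\le n,n'\lesssim m^{-2}$.

(c) $G_w\,q\,S\lesssim m^{-1}(D+mS_0)$.

(d) $G_w\,k\,S\lesssim D+mS_0$.

*Proof.* (a) By (3.6), $HS_0\lesssim m^2DS_0\le m^2GS_0\lesssim S_0$. Also $Hg\le D$.

(b) Since $HS\asymp D\phi$ and $\kappa PD\le D$, we have $P^nHS\lesssim HS$. Now use $\kappa Q\le H$ and $GP^{n'}\lesssim S$.

(c) Let $B_n$ be Brownian motion from $x$, observed at integer times. Kill each of its beads $b$ independently with probability $1-w(b)$, and let $\tau$ be the index of the first killed bead. Then $H(x,v)\,dv=\mathbb E[\kappa^\tau;B_\tau\in dv]$. By the Markov property and (3.2),
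$$(G_wqS)(x,y)=\mathbb E\Big[\kappa^\tau\sum_{n<\tau}S(B_\tau-B_n)S(B_n-y)\Big]\lesssim\mathbb E\big[\kappa^\tau S(B_\tau-y)\,Y_\tau\big],$$
where
$$Y_n=\sup_v\sum_{j<n}(1+|B_j-v|)^{-1}.$$
Use $Y_\tau\le m^{-1}+mY_\tau^2$. The first term gives $m^{-1}HS$, which is covered by (a). For the second, $S\lesssim G*\phi$ and the monotonicity of $Y_n$ give
$$\mathbb E\big[\kappa^\tau S(B_\tau-y)Y_\tau^2\big]\lesssim\sum_{n\ge1}\kappa^n\,\mathbb E\big[\phi(B_n-y)Y_n^2\big].\tag{4.1}$$
The right side no longer depends on $w$. It remains to bound it by $Cm^{-1}S_0(x-y)$.

For dyadic $r\in[1,\sqrt n]$, tile space by cubes of side $r$. Let $N_\square$ count the indices $j<n$ with $B_j\in\square$. From any starting point, the expected total number of visits to a cube is $O(r^2)$. Hence $\sum_\square\mathbb EN_\square^4\lesssim nr^6$, and
$$\|Y_n\|_4\lesssim\sqrt n+\sum_rr^{-1}\big\|\max_\square N_\square\big\|_4\lesssim\sqrt n+\sum_rn^{1/4}r^{1/2}\lesssim\sqrt n.$$

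Split the sum defining $Y_n$ at $j=n/2$. Each resulting supremum is independent of at least $n/2$ increments of $B$. Integrating these out gives $\mathbb E[p(B_n-y)Y_n^4]\lesssim n^{-3/2}n^2$. By Cauchy–Schwarz,
$$\mathbb E\big[p(B_n-y)Y_n^2\big]\lesssim n^{-1/2}e^{-|x-y|^2/8(n+1)}.$$
The sum against $\kappa^n$ is at most $Cm^{-1}e^{-0.6m|x-y|}\lesssim m^{-1}S_0(x-y)$. By (3.3), convolution with $\delta+m^3S_0$ preserves the bound $Cm^{-1}S_0$. This bounds (4.1) as required.

(d) Here we use the product form of $w$. We have $1-w\le(1-w_1)+(1-w_2)$, $1-w_i\le1-w$, and $p_{1/2}\lesssim p_{3/2}$. Together these give
$$Q(s,s)\lesssim(QP+PQ)(s,s).$$
With (3.1), it follows that $kS\lesssim P^nQS$ for a fixed large $n$. Moreover
$$P^nQ\le P^{n+1}-P_w^{n+1}=\sum_{j=0}^nP_w^jQP^{n-j}.$$
Hence $G_wkS\lesssim HS$, and (a) applies. ∎

## 5. Expansion in the full propagator

In this section we assume, for some $t\le1$, the hypothesis
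$$Z_w<\infty\quad\text{and}\quad|\gamma_w-g_w|\le D_w+mS_0\qquad\text{for all }w\in\mathcal W_t.\tag{B$_t$}$$
Below, $w\in\mathcal W_t$. The hypothesis and the chain rule give
$$|\Gamma_w-G|\le2D+mS_0,\qquad\Gamma_w(\mathbf l)\le\mathcal G(\mathbf l).\tag{5.1}$$
Note that $Z_w(\mathbf l)$ is increasing in $w$. Let $w'$ be an environment with $we_b\le w'\le w$. Then $1-\prod(1-f)\le\sum f$ and marking give
$$\frac{|Z_{w'}(\mathbf l)-Z_w(\mathbf l)|}{Z_w}+|\Gamma_{w'}(\mathbf l)-\Gamma_w(\mathbf l)|\lesssim\int db'\,f(b,b')\,\mathcal G(\mathbf l*b').\tag{5.2}$$
This bound does not decay when $b$ is far from the legs. The next lemma supplies that decay. Put
$$h(b,b',b'')=f(b,b')\big(f(b,b'')+f(b',b'')\big).$$

**Lemma 7.** There is a kernel $\tilde f\ge0$, independent of $w$, with
$$\iint W_{x_1y_1}(db)W_{x_2y_2}(db')\,\tilde f(b,b')\lesssim a^2S(x_1-x_2)^2e^{-c|x_1-y_1|^2-c|x_2-y_2|^2},\tag{5.3}$$
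such that for every leg $l$ and bead $b$,
$$|\Gamma_{we_b}(l)-\Gamma_w(l)|\lesssim\int db'\,(f+\tilde f)(b,b')\,\mathcal G(l_{b'}),\tag{5.4}$$
$$\begin{aligned}&\Big|\Gamma_{we_b}(l)-\Gamma_w(l)+z\int db'\,w(b')f(b,b')\Gamma_w(l_{b'})\Big|\\&\qquad\lesssim\int db'\,\tilde f(b,b')\mathcal G(l_{b'})+\iint db'db''\,h(b,b',b'')\,\mathcal G(l_{b'}*b'').\end{aligned}\tag{5.5}$$

*Proof.* Interpolate with $w_s=w\,(1-sf_1(b,\cdot))(1-sf_2(b,\cdot))\in\mathcal W_t$. Then $|\dot w_s|\le2wf(b,\cdot)$ and $\int_0^1\dot w_s\,ds=-wf(b,\cdot)$. The expected number of beads is finite by (5.1), so we may differentiate under the integral. Marking and the chain rule give
$$\begin{aligned}\partial_s\Gamma_{w_s}(l)=z\int db'\,\dot w_s(b')\,\frac{Z_{w_se_{b'}}}{Z_{w_s}}\Big\{&\Gamma_{w_se_{b'}}(l_{b'})\\&+\int\Gamma_{w_se_{b'}}(b'_+\to b'_-;d\omega)\big[\Gamma_{w_se_{b'}e_\omega}(l)-\Gamma_{w_s}(l)\big]\Big\}.\end{aligned}\tag{5.6}$$

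Define an operator $\mathcal L$ on $L^2(\nu)$ by
$$\langle\psi,\mathcal L\psi'\rangle=\int db\,\psi(b)\psi'(b)\,\mathcal G(b_+,b_-)+\iint db\,db'\,\psi(b)\psi'(b')\,\mathcal G(b_+,b'_-)\mathcal G(b'_+,b_-).$$
If $\chi_i(b)=1$, then
$$\int db'\,\chi_j(b')\,\mathcal G(b_+,b'_-)\mathcal G(b'_+,b_-)\lesssim e^{|b_+-b_-|}S(i-j)^2.$$
The Schur test gives $\|\chi_i\mathcal L\chi_j\|\lesssim S(i-j)^2$. By (3.4), $S^2*S^2\lesssim m^{-1}S^2$. With Lemma 4(b) we obtain
$$\|\chi_i\mathcal L(F\mathcal L)^n\chi_j\|\lesssim(Ca/m)^nS(i-j)^2.\tag{5.7}$$

Fix $l$. Call $\Phi$ a *majorant* if $|\Gamma_{we_b}(l)-\Gamma_w(l)|\le\Phi(b)$ for all $b$ and all $w\in\mathcal W_t$. A constant multiple of the indicator that $b$ comes within distance $1$ of $\Lambda$ is a majorant, and it lies in $L^2(\nu)$.

Given a majorant $\Phi$, telescope the square bracket in (5.6) over $b'$ and the beads of $\omega$. This bounds the second term of (5.6) by $C_2(F\mathcal L\Phi)(b)$, for a universal $C_2$. Hence
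$$C\int db'\,f(\cdot,b')\,\mathcal G(l_{b'})+C_2F\mathcal L\Phi$$
is again a majorant. Now iterate. For large $M$, (5.7) shows that $(C_2F\mathcal L)^n\Phi(b)\to0$ for every $b$, because $f(b,\cdot)\in L^2(\nu)$. This proves (5.4) with
$$\tilde f(\cdot,b')=\sum_{n\ge1}(C_2F\mathcal L)^nf(\cdot,b').$$
The left side of (5.3) equals $\sum_{n\ge1}C_2^n\langle f_{x_1y_1},\mathcal L(F\mathcal L)^{n-1}f_{x_2y_2}\rangle$. So (5.3) follows from (5.7) and Lemma 4(a).

Using the majorant (5.4), the second term of (5.6) is at most $C\int db'\,\tilde f(b,b')\mathcal G(l_{b'})$. In the first term, use (5.2) to replace $Z_{w_se_{b'}}(l_{b'})/Z_{w_s}$ by $\Gamma_{w_s}(l_{b'})$, and then by $\Gamma_w(l_{b'})$. Integration over $s$ gives (5.5). ∎

Put
$$\mathcal X(l,l')=\iint db\,db'\,(f+\tilde f)(b,b')\,\mathcal G(l_b)\mathcal G(l'_{b'}).$$
Telescoping (5.4) gives
$$\int\Gamma_w(l;d\omega)\,|\Gamma_{we_\omega}(l')-\Gamma_w(l')|\lesssim\mathcal X(l,l').\tag{5.8}$$

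**Lemma 8.** Write $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_4)=(l_b,l'_{b'})$. Then
$$\Gamma_w(l,l')=\Gamma_w(l)\Gamma_w(l')-z^2\iint db\,db'\,w(b)w(b')f(b,b')\prod_{i=1}^4\Gamma_w(\lambda_i)+O(E_1+E_2+E_3),$$
where
$$E_1=\iint db\,db'\,\tilde f(b,b')\,\mathcal G(\boldsymbol\lambda),\qquad E_2=\iiint db\,db'db''\,h(b,b',b'')\,\mathcal G(\boldsymbol\lambda*b''),$$
$$E_3=\iint db\,db'\,f(b,b')\sum_{i<j}\mathcal X(\lambda_i,\lambda_j)\prod_{n\ne i,j}\mathcal G(\lambda_n).$$

*Proof.* Let $\omega'$ be the part of a path $\omega$ that precedes its bead $b$. By the chain rule,
$$\Gamma_w(l,l')-\Gamma_w(l)\Gamma_w(l')=\int\Gamma_w(l;d\omega)\sum_{b\in\omega}\big[\Gamma_{we_{\omega'}e_b}(l')-\Gamma_{we_{\omega'}}(l')\big].$$
Apply (5.5) in the environment $we_{\omega'}$, and mark $b$. The error is $O(E_1+E_2)$. The main term is $-z^2\iint db\,db'\,w(b)w(b')f(b,b')\,J$, with
$$J=\frac1{Z_w}\int Z_{we_b}(\lambda_1,\lambda_2;d\omega',d\omega'')\;e_{\omega'}(b')\;\Gamma_{we_{\omega'}}(\lambda_3,\lambda_4).$$
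As in (5.2), dropping $e_b$ and $e_{\omega'}(b')$ costs $O(E_2)$. Then $J$ becomes
$$\int\Gamma_w(\lambda_1;d\omega')\,\Gamma_{we_{\omega'}}(\lambda_2)\,\Gamma_{we_{\omega'}}(\lambda_3,\lambda_4).$$
Use (5.8) to factor the last term, and then three more times to remove $e_{\omega'}$ from the three factors. This costs $O(E_3)$. ∎

Let $K_w^s(x,u;v_1,v_2)=K_w(x,u;v_1,v_2)+K_w(x,u;v_2,v_1)$. Define the self-energies
$$\Sigma_1^w(x,v)=\int K^s_w(x,u;v_1,v)\,\Gamma_w(v_1,u),$$
$$\Sigma_2^w(x,v)=\int K^s_w(x,u;v_1,v_2)\,\Gamma_w(v_1,u_1)\Gamma_w(v_2,u_2)\,K_w(u_1,u_2;v',v)\,\Gamma_w(v',u).$$
All variables except $x$ and $v$ are integrated.

**Lemma 9.** $\Gamma_w=\delta+\big(zP_w-z^2\Sigma_1^w+z^4\Sigma_2^w\big)\Gamma_w+O(a^2S)$.

*Proof.* Separating the first bead gives
$$\gamma_w(x,y)=z\int dx'\int W_{xx'}(db)\,w(b)\,\frac{Z_{we_b}(l)}{Z_w},\qquad l=(x'\to y).$$
For numbers $s_i\in[0,1]$ we have $|\prod(1-s_i)-1+\sum s_i|\le\sum_{i\ne j}s_is_j$. With marking and (5.2), this gives
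$$\frac{Z_{we_b}(l)}{Z_w}=\Gamma_w(l)-z\int db'\,w(b')f(b,b')\Gamma_w(l*b')+O\Big(\iint db'db''\,h\;\mathcal G(l*b'*b'')\Big).$$
By (3.10) with $\theta=1$ and Lemma 5, the error contributes $O(a^2S)$ to $\gamma_w$. The middle term contributes
$$-z^2\int K_w^s(x,u;v_1,v_2)\,\Gamma_w(v_1\to u,\ v_2\to y).$$
Insert Lemma 8. Its two main terms give $-z^2\Sigma_1^w\Gamma_w+z^4\Sigma_2^w\Gamma_w$. We bound the errors by Lemma 5.

- For $E_2$, use (3.10) with $\theta=\frac34$. The exponents sum to $\frac52$. The contribution is at most $Ca^{5/2}S_3*S\lesssim a^{5/2}\log(2/m)\,S\lesssim a^2S$.
- For $E_1$, use (5.3). The contribution is at most $Ca^3\mathcal D$, where $\mathcal D=\big[(S^2*S^2)\cdot S\big]*S$.
- For the $f$ part of $E_3$, there are three vertices with one singular factor each. Every choice of $i<j$ gives at most $Ca^3\mathcal D$.
- The $\tilde f$ part of $E_3$ has one more vertex and one more factor $a$. Integrating that vertex with (3.4) gives at most $Ca^4m^{-1}\mathcal D$.

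By (3.3), $\mathcal D\lesssim m^{-1/2}S_{5/2}*S\lesssim m^{-1}S$. Since $a\le m$, all errors are $O(a^2S)$. ∎

## 6. Proof of Proposition 3

Let $\Sigma_1,\Sigma_2$ be the self-energies with $K_w,\Gamma_w$ replaced by $K,G$. They are even convolution kernels that depend only on $V$ and $m$. Lemma 5 gives
$$\Sigma_1(x)\lesssim ae^{-c|x|^2},\qquad\Sigma_2\lesssim a^2S_3.$$
Under (B$_t$), the same bounds hold for $\Sigma_1^w$ and $\Sigma_2^w$.

Put $\sigma_i=\int\Sigma_i$. Then $\sigma_1\lesssim a$ and $\sigma_2\lesssim a^2\log(2/m)\lesssim a$. We choose $z$ to be the solution near $\kappa$ of
$$z-z^2\sigma_1+z^4\sigma_2=\kappa.\tag{6.1}$$
It satisfies $|z-\kappa|\lesssim a$.

**Lemma 10.** Assume (B$_t$), and let $\mathcal E=|\Sigma_1^w-\Sigma_1|+|\Sigma_2^w-\Sigma_2|$. Then
$$(P\mathcal ES)(x,y)\lesssim a\big(q(x)+m+\sqrt{k(x)}\big)S(x-y)+a^2m^{-1/2}S_{3/2}(x-y).$$

*Proof.* Telescope each difference, so that one line or one vertex is changed at a time. By (5.1), a changed line with ends $s,t$ gives the factor $(2D+mS_0)(s,t)$. By (3.9), a changed vertex gives a factor $\sqrt{Q(s,t)}$, where $s,t$ are the endpoints of one of its beads.

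*First order.* By (3.1), we may replace the final factor $S(v-y)$ by $S(x-y)$ at the cost of a smaller Gaussian constant. For a changed line, hold $s,t$ fixed and apply Lemma 5. With Lemma 6(b), this gives
$$Ca\iint e^{-c|s-x|^2-c|t-x|^2}(2D+mS_0)(s,t)\,ds\,dt\lesssim a\,(q(x)+m).$$
For a changed vertex, Cauchy–Schwarz in all variables separates the singular factor from $\sqrt Q$ and gives $Ca\sqrt{k(x)}$. The $\delta$ in the definition of $k$ covers the case where the line joins the two ends of the bead.

*Second order.* Let $A=P|\Sigma_2^w-\Sigma_2|$, so that $A\lesssim a^2S_3$. In $\int A(x,v)S(v-y)\,dv$, the region $|v-x|\ge\langle x-y\rangle/2$ gives the last term of the lemma, by (3.5). Elsewhere $S(v-y)\lesssim S(x-y)$. Since $a\le m$, it suffices to prove
$$\int A(x,v)\,dv\lesssim a^2\big(1+q(x)/m\big)+a\sqrt{k(x)}.\tag{6.2}$$
Hold $s,t$ fixed and apply Lemma 5. The left side of (6.2) is at most $Ca^2(A_1+A_2)$, where
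$$A_1=\iint e^{-c|s-x|^2}S(t-x)^2\big(D(s,t)+D(t,s)+m\big)\,ds\,dt,$$
$$A_2=\iint e^{-c|s-t|^2}\sqrt{Q(s,t)}\,\Big(S(s-x)^3+\log(2/m)\,e^{-c|s-x|^2}\Big)\,ds\,dt.$$
Below, $r$ runs over the dyadic numbers in $[1,2/m]$.

In $A_1$, the term $m$ contributes $O(1)$. So does the region $|t-x|\ge1/m$, because $D\lesssim S$. In the remaining region, $S^2\lesssim\sum_rr\,p_{r^2}$. Lemma 6(b) then gives $A_1\lesssim1+q(x)/m$.

In $A_2$, the logarithmic term is at most $C\log(2/m)\sqrt{k(x)}\lesssim a^{-1}\sqrt{k(x)}$. In the other term, the region $|s-x|\ge1/m$ contributes $O(1)$. In the remaining region, $S(s-x)^3\lesssim\sum_rr^{-3}1_{|s-x|\le r}$. For $|s-x|\le r$, (3.1) gives $e^{-c|s-t|^2}\lesssim rS(t-x)$. By Cauchy–Schwarz and Lemma 6(b), this region contributes at most
$$C\sum_r\big(r\,(P^{r^2}QS)(x,x)\big)^{1/2}\lesssim\sqrt{q(x)/m}.$$
This proves (6.2). ∎

### The hypothesis improves itself

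Assume (B$_t$), and put
$$\Pi=(z-\kappa)P-z^2\Sigma_1+z^4\Sigma_2.$$
Lemma 9 says that $\Gamma_w=\delta+\kappa P_w\Gamma_w+\Pi\Gamma_w+\mathcal R$, with $|\mathcal R|\lesssim(aQ+\mathcal E)\mathcal G+a^2S$. Iterating this equation and using $G_w=(1-H)G$, we obtain
$$|\gamma_w-g_w|\lesssim(1+H)\,|G*\Pi|\,\mathcal G+aH\mathcal G+G_w\mathcal E\mathcal G+a^2G*S.\tag{6.3}$$
We bound the four terms in turn.

**First term.** By (6.1),
$$\Pi=(z-\kappa)(p-\delta)-z^2(\Sigma_1-\sigma_1\delta)+z^4(\Sigma_2-\sigma_2\delta).$$
The first two summands are even, have integral zero and have Gaussian tails. By Taylor's formula, their convolutions with $g$ are $O(aS_3)$. For the third, the gradient bound on $g$ and (3.5) give
$$\int\Sigma_2(v)\,|g(x-v)-g(x)|\,dv\lesssim a^2\langle x\rangle S_2(x)+a^2m^{-1/2}S_{3/2}(x)\lesssim a^2m^{-1/2}S_{3/2}(x).$$
Also $|\Pi|\lesssim aS_3$. Hence $|G*\Pi|\lesssim aS_3+a^2m^{-1/2}S_{3/2}$. By (3.3) with $\theta=0$ and Lemma 6(a), the first term of (6.3) is $O(aS_0)$.

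**Second term.** By $H\le D$ and Lemma 6(a), it is $O(a(D+mS_0))$.

**Third term.** Since $G_w\le\delta+G_wP$,
$$G_w\mathcal E\mathcal G\lesssim\mathcal E\mathcal G+G\mathcal E+G_wP\mathcal ES.$$
We have $\mathcal E\lesssim aS_3$, so the first two summands are $O(aS_0)$. For the last, use Lemma 10 and $\sqrt k\le k/m+m$. Lemma 6(c) and (d) control the terms containing $q$ and $k$. The others are controlled by $G*S\lesssim m^{-1}S_0$ and $G*S_{3/2}\lesssim m^{-1/2}S_0$. The total is $O\big(\frac am(D+mS_0)\big)$.

**Fourth term.** It is $O(a^2m^{-1}S_0)$.

Thus (B$_t$) implies (2.3) on $\mathcal W_t$. We fix $M$ so large that the constant in (2.3), multiplied by $a/m$, is at most $\frac12$.

### Continuity

Fix $\Lambda$ and $m$. In this step only, constants may depend on them. Both $\gamma_w$ and $g_w$ vanish outside $\Lambda\times\Lambda$, and $mS_0$ is bounded below on $\Lambda\times\Lambda$. For small $t$, dropping all interactions gives $Z_w<\infty$ and $\gamma_w,g_w=O(t)$. So (B$_t$) holds for small $t$.

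Suppose (B$_t$) holds. Let $(1+\epsilon)t\le1$ and $w'\in\mathcal W_{(1+\epsilon)t}$, and put $w=w'/(1+\epsilon)\in\mathcal W_t$. Passing from $w$ to $w'$ inserts the factor $(1+\epsilon)^{\mathcal N}$, where $\mathcal N$ is the number of beads.

Marking $j$ beads in $Z_w$ or $Z_w(x\to y)$ produces at most $(j+1)!$ lists. By (5.1) and the boundedness of $P\mathcal G$, each contributes at most $C^{j+1}Z_w$. The binomial expansion of $(1+\epsilon)^{\mathcal N}$ therefore converges for small $\epsilon$. It gives $Z_{w'}<\infty$ and $\gamma_{w'}=\gamma_w+O(\epsilon)$, uniformly in $t$ and $w'$. Likewise $g_{w'}=g_w+O(\epsilon)$. Hence
$$|\gamma_{w'}-g_{w'}|\le\tfrac12(D_{w'}+mS_0)+O(\epsilon).$$
So (B$_{(1+\epsilon)t}$) holds for all $\epsilon$ below a threshold independent of $t$. After finitely many steps we reach (B$_1$), and with it (2.3). ∎

## 7. Proof of Theorem 2

Put $\mu(m)=\log z$.

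**Parts (a) and (b).** Apply (2.3) with $w=t1_\Lambda$. Since $g_w=g-D$, this gives $\gamma_w\le g+CaS_0$, which is (a). For $w=1_\Lambda$, the kernel $D(x,y)$ is the free weight of the paths that leave $\Lambda$. It is bounded, and it tends to zero as $\operatorname{dist}(x,\Lambda^c)\to\infty$. This gives (b).

**Formula (1.1).** By the Markov property and the identity $\eta-p_{2t}*\eta=\int_0^tp_{2s}*U\,ds$,
$$\mathbb P_r(\tau<t)=\int_0^t(p_{2s}*U)(r)\,ds+\varepsilon_t(r),\qquad\varepsilon_t(r)=\mathbb E_r\big[1_{\tau<t}\,\eta(X_t)\big].\tag{7.1}$$
For $t\le1$, time reversal and (3.7) give $\|\varepsilon_t\|_1=\int\eta(r)\,\mathbb P_r(\tau<t)\,dr\lesssim a^2$. In particular, the integral of $K$ over three of its arguments is
$$K_*=8\pi a+O(a^2).$$

Integrate out the centre of mass in $\sigma_1$. With $\tilde g=p_{1/2}*G$, this gives
$$\sigma_1=\sum_\pm\int dr\;\mathbb E_r\Big[1_{\tau<1}\,\tilde g\Big(\frac{r\pm X_1}2\Big)\Big].$$
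The function $\tilde g$ and its derivatives are bounded uniformly in $m$, and $|X_\tau|\le R$. Conditioning at time $\tau$ therefore replaces $\tilde g(\cdots)$ by $\psi_\tau(r)+O(R)$, where $\psi_t(r)=(p_{(1-t)/2}*\tilde g)(r/2)$.

Insert (7.1). After an integration by parts in $t$, the term $\varepsilon_t$ contributes $O(a^2)$. For $|v|\le R$,
$$\int\psi_t(r)\,p_{2t}(r-v)\,dr=(p*G)(v/2)=g(0)/\kappa+O(R).$$
Hence $\kappa\sigma_1=16\pi a\,g(0)+O(aR)$.

In $\sigma_2=\int\Sigma_2(0,v)\,dv$, the terms containing a $\delta$ are $O(a^2)$. In the remaining term, replace each of the three lines by $g(v)$. By the gradient bound, this costs $O(a^2I_4)=O(a^2)$. Thus
$$\sigma_2=2K_*^2\int g^3+O(a^2).$$
Comparing the sum defining $g$ with an integral gives $g(x)=e^{-m|x|}/(4\pi|x|)+O(|x|^{-3})$ for $|x|\ge1$. So $\int g^3=(16\pi^2)^{-1}\log(1/m)+O(1)$, and
$$\sigma_2=8a^2\log(1/m)+O(a^2).$$
By (6.1), $\log z=-m^2+\kappa\sigma_1-\kappa^3\sigma_2+O(a^2)$. Since $(1-\kappa^3)\sigma_2=O(a^2)$, formula (1.1) follows.

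**Part (c).** The integral of $u_L$ is twice that of $\Gamma_w(l,l')-\Gamma_w(l)\Gamma_w(l')$, with $w=1_{\Lambda_L}$, $l=(0\to y_1)$ and $l'=(x_2\to y_2)$. Apply Lemma 8. By Lemma 5, (3.4), (5.3) and (3.10) with $\theta=1$, the three errors integrate to $O(a^2m^{-9})$.

As $L\to\infty$, we have $K_w\to K$ and $D\to0$ pointwise. Also $|\Gamma_w-G|\le2D+CaS_0$, with $\int G=(1-\kappa)^{-1}$ and $\int S_0\lesssim m^{-3}$. By dominated convergence, every limit point of the main term is
$$-z^2K_*(1-\kappa)^{-4}\big(1+O(a/m)\big).$$
Since $\kappa^2(1-\kappa)^{-4}=(2\sinh(m^2/2))^{-4}$, this proves (c). ∎

## 8. Proof of Theorem 1

Scale lengths so that $T=1$. We first find a fugacity $z_*$ and a bounded, exponentially decaying function $\bar\gamma$, with $\bar\gamma(0)\lesssim\rho$, that have two properties.

- **(P1)** For every $\Lambda$ and every fugacity at most $z_*$, the $k$-particle density matrix is bounded by the permanent of $\big(\bar\gamma(x_i-y_j)\big)_{i,j\le k}$.
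- **(P2)** At fugacity $z_*$, the lower limit of the density in $\Lambda_L$ exceeds $\rho$.

*The case $\rho\ge p(0)/4$.* For small $c_0$ we have $R\le1/M$. Take $m=Ma$, $z_*=e^{\mu(m)}$ and $\bar\gamma=C_1S$. Then (P1) is (5.1). By Theorem 2(b), the lower limit of the density is at least $g(0)-Ca\ge\rho_0-C'a$, with $C'$ universal. On the other hand,
$$\rho_0=\rho\,(T/T_c^0)^{3/2}\ge\rho+C_0\,a\,(p(0)/4)^{4/3}.$$
So (P2) holds when $C_0$ is large.

*The case $\rho<p(0)/4$.* Take $z_*=2\rho/p(0)<\frac12$ and $\bar\gamma=\sum_{n\ge1}z_*^np_n$. Dropping interactions gives (P1). Now $R$ may be large, but the argument for (3.7) still gives $\int\mathbb P_r(\tau\le1)\,dr\lesssim a(1+R^2)$.

Keep only the one-bead paths in $\gamma_\Lambda(x,x)$. By marking, $1-Z_{we_b}/Z_w\lesssim z_*\int f(b,b')\,\nu(db')$. The proof of Lemma 4(b) then shows that the lower limit of the density is at least
$$z_*p(0)-Cz_*^2\,a(1+R^2)=2\rho\big(1-C'\rho a(1+R^2)\big).$$
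Since $\rho a(1+R^2)\le c_0+c_0^3$, (P2) holds for small $c_0$.

**Grand canonical statement.** The finite-volume density increases with the fugacity. By (P2), the fugacities of the given states are eventually at most $z_*$, and (P1) gives the claim.

**Canonical statement.** We use the existence of the canonical thermodynamic limit [15, §3.5]. It states that $-L^{-3}\log Z_{N,\Lambda_L}\to\mathcal F(\rho')$ whenever $N/L^3\to\rho'$ with $\rho'$ below the close-packing density, and that $\mathcal F$ is convex and continuous there. The close-packing density is at least $cR^{-3}$, which exceeds $2\bar\gamma(0)$ for small $c_0$.

By (P1), at fugacities up to $z_*$, the $k$-th factorial moment of the particle number is at most $(\bar\gamma(0)L^3)^k(1+o(1))$. So densities above $2\bar\gamma(0)$ are negligible, both in probability and in the mean.

Let $\mu$ be a subgradient of $\mathcal F$ at $\rho$. If $e^\mu>z_*$, the state at fugacity $z_*$ would concentrate on densities at most $\rho+o(1)$, contradicting (P2). Hence $e^\mu\le z_*$. Since $\rho$ maximizes $\mu\rho'-\mathcal F(\rho')$, the grand canonical state at $\mu$ gives probability $e^{-o(L^3)}$ to having exactly $N$ particles.

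Let $n_\varphi$ be the occupation number of a normalized one-particle state $\varphi$. By (P1), its $k$-th factorial moment is at most $k!\,\|\bar\gamma\|_1^k$. With $\theta=1/(2\|\bar\gamma\|_1)$, the grand canonical expectation of $(1+\theta)^{n_\varphi}$ is therefore at most $2$. Its canonical expectation is then at most $e^{o(L^3)}$. By Jensen's inequality, the canonical expectation of $n_\varphi$ is $o(L^3)$, uniformly in $\varphi$. ∎
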